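\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\tG}{\tilde G}
\newcommand{\tF}{\tilde F}

\title[Global stability far from equilibrium]{Rarefied Boltzmann flows driven by incoming data: uniform entropy bound and global stability far from equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

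\begin{document}

\begin{abstract}
We study the hard sphere Boltzmann equation in a bounded domain, with incoming data that may depend on time and be far from every Maxwellian. Suppose that the Knudsen number exceeds a threshold determined by these data and the diameter of the domain. We prove that DiPerna-Lions solutions with arbitrarily large initial mass, energy and entropy then have uniformly bounded entropy, and that they all approach the same bounded solution in $L^1$. In particular, steady and time-periodic flows are unique in the large. The proof rests on an $H$-theorem for the part of the solution lying above a Maxwellian, whose error is controlled by the kinetic energy independently of the density.
\end{abstract}
\maketitle

\section{Introduction}

A dilute gas is described by its phase space density $F(t,x,v)\ge0$, which obeys the Boltzmann equation
\begin{equation}\label{BE}
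\partial_tF+v\cdot\nabla_xF=\lambda\,Q(F,F).
\end{equation}
Here $t\ge0$, $v\in\R^3$, and $x$ lies in a smooth bounded domain $\Omega\subset\R^3$, not necessarily convex. The parameter $1/\lambda$ is the Knudsen number, and $Q$ is the collision operator recalled below. Of the initial datum we ask only that
\begin{equation}\label{IC}
F|_{t=0}=F_0\ge0,\qquad \iint_{\Omega\times\R^3}F_0\,(1+|v|^2+|\log F_0|)\dd v\dd x<\infty .
\end{equation}

Global solutions for such data were constructed by DiPerna and Lions \cite{DL,DL2} in the whole space. Domains with boundary were treated by Hamdache \cite{Ham} and Mischler \cite{Mis}, among others. For prescribed incoming data, Jiang and Zhang \cite{JZ} obtained solutions whose entropy inequality controls the entire outgoing trace. Regularity of these solutions is unknown, and the preprint \cite{OAI} reports that uniqueness fails on the torus.

The long time behavior of large solutions has been studied when the boundary is compatible with an equilibrium. The relative entropy then decreases, and the solutions approach Maxwellians; see Desvillettes \cite{Des90}, Lions \cite{Lio}, and Arkeryd and Nouri \cite{AN97}. The last paper also allows a varying wall temperature, but only for a collisionless gas. Rates of convergence are known under additional a priori bounds \cite{DV,HJKLP}.

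Much less is known when the boundary keeps the gas out of equilibrium. Using the method of Guo \cite{Guo}, Esposito, Guo, Kim and Marra \cite{EGKM} constructed steady states for a nearly constant wall temperature and proved their local stability. Duan, Huang, Wang and Zhang \cite{DHWZ} treated soft potentials and allowed perturbations of large amplitude which are small in an integral norm. Medina \cite{Med} treated the Maxwell boundary condition. In these works both the boundary data and the initial data are close to a Maxwellian. For large incoming data, Arkeryd and Nouri \cite{AN02} found steady solutions after truncating the collisions at small velocities, without uniqueness or stability.

This leaves a basic question: does a large solution, driven far from equilibrium, settle down to a steady flow? The boundary now supplies relative entropy at a positive rate, so the $H$-theorem only gives bounds that grow linearly in time. To our knowledge, even the boundedness of the entropy has remained open.

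We answer the question for hard spheres with incoming data at large Knudsen number. Theorem \ref{thm-f} constructs a bounded solution $f$ defined for all $t\in\R$. This step is of a classical kind; see \cite{Mas} for steady problems at large Knudsen number. The main result, Theorem \ref{thm-main}, says that $f$ attracts the DiPerna-Lions solutions issued from all data \eqref{IC}, with a threshold for $\lambda$ that does not depend on $F_0$. We first specify the setting.

\subsection{Hard sphere collisions}
Let $\mathrm{d}\omega$ be the uniform probability measure on $\mathbb S^2$, and put
\[
v'=\tfrac{v+v_*}2+\tfrac{|v-v_*|}2\,\omega,\qquad v_*'=\tfrac{v+v_*}2-\tfrac{|v-v_*|}2\,\omega .
\]
We write $g_*,g',g_*'$ for the values of $g$ at $v_*,v',v_*'$. Then $Q(F,F)=Q^+(F,F)-F\nu[F]$, where
\[
Q^+(g,k)=\iint g'k'_*\,|v-v_*|\dd\omega\dd v_*=Q^+(k,g),\qquad \nu[g]=\int g_*|v-v_*|\dd v_* .
\]

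\subsection{Incoming data}
We assume $0\in\Omega$ and put $\ell=\operatorname{diam}\Omega$, $\OO=\Omega\times\R^3$, $\OO_T=(0,T)\times\OO$ and $\Omega_T=(0,T)\times\Omega$. With $\mathrm n$ the outer normal, the sets $\Sigma_\pm=\{(x,v)\in\partial\Omega\times\R^3:\pm v\cdot\mathrm n>0\}$ carry the measure $\mathrm{d}\mu=|v\cdot \mathrm n|\dd v\dd\sigma_x$. Traces on $\Sigma_\pm$ are denoted by $\gamma_\pm$. The boundary condition is
\begin{equation}\label{BC}
\gamma_-F=Z,
\end{equation}
with $Z$ measurable on $\R\times\Sigma_-$. Let $\tau(x,v)\le\ell/|v|$ be the backward exit time from $\Omega$. The free molecular flow is $Z^\flat(t,x,v)=Z(t-\tau,x-\tau v,v)$. We assume that, for some $A,c_0>0$ and almost everywhere,
\begin{equation}\label{Z}
0\le Z\le Ae^{-|v|^2},\qquad \int_{\R^3}Z^\flat(t,x,v)\dd v\ge c_0 .
\end{equation}
Any other Gaussian upper bound reduces to this one by a change of units. Thus \eqref{Z} covers all wall Maxwellians whose velocity is bounded and whose density and temperature are bounded above and away from zero, however strongly they vary with $(t,x)$.

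\subsection{The rarefied regime}
Taking $\lambda$ small does not make the problem perturbative. The function $\lambda F$ solves \eqref{BE} with coefficient one, and its initial datum is still arbitrary. Only the gas that enters is rarefied. The gas inside may be dense and cold, so that it hardly moves and shields its own interior from the incoming particles. We have to show that such a state cannot sustain itself on the free energy supplied at the boundary.

\section{Preliminaries and main results}

We write $\jv=1+|v|$, $\Lambda=\partial_t+v\cdot\nabla_x$, $B_R=B(0,R)$ and $|g|_j=\int\jv^j|g|\dd v$. The measure
\[
\mathrm{d}b=|v-v_*|\dd\omega\dd v_*\dd v
\]
is invariant under the exchanges $v\leftrightarrow v_*$, $v'\leftrightarrow v'_*$ and $(v,v_*)\leftrightarrow(v',v'_*)$. For fixed $v_*$ and $\Phi\ge0$, Carleman's representation \cite{Car} reads
\begin{equation}\label{Carl}
\iint\Phi(v',v'_*)|v-v_*|\dd\omega\dd v=\frac1\pi\int_{\R^3}\frac{\mathrm{d} y}{|y|}\int_{y^\perp}\Phi(v_*+y,v_*+z)\dd z ,
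\end{equation}
with $v=v_*+y+z$. Since $v'$ is uniformly distributed on a sphere of diameter $|v-v_*|$,
\begin{equation}\label{cap}
\int\one_{v'\in B(u,r)}\dd\omega\le\frac{4r^2}{|v-v_*|^2},\qquad \int\frac{\mathrm{d}\omega}{|v'|}\le\frac2{|v-v_*|}.
\end{equation}
Both $\langle v'\rangle$ and $|v-v_*|$ are at most $\jv\langle v_*\rangle$. Hence, for $g,k\ge0$,
\begin{equation}\label{gain}
\int Q^+(g,k)\frac{\mathrm{d} v}{|v|}\le2|g|_0|k|_0,\qquad |Q^+(g,k)|_j\le|g|_{j+1}|k|_{j+1}\quad(j=0,1).
\end{equation}

\begin{lemma}[Green formula; see \cite{CIP,Mis}]\label{green}
Let $g\in L^\infty(\OO_T)$, with $\Lambda g\in L^1(\Omega_T\times B_R)$ for all $R$. Then $g$ is absolutely continuous on almost every characteristic. Its end values define $g(0)$, $g(T)$ and $\gamma_\pm g$, and
\begin{equation}\label{G}
\Big[\int_\OO g\psi\Big]_0^T+\int_0^T\!\!\int_{\Sigma_+}\psi\,\gamma_+g\dd\mu\dd t-\int_0^T\!\!\int_{\Sigma_-}\psi\,\gamma_-g\dd\mu\dd t=\int_{\OO_T}(g\Lambda\psi+\psi\Lambda g)
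\end{equation}
for every measurable $\psi$ which is bounded in $C^1_{t,x}$ uniformly in $v$ and vanishes for large $|v|$.
\end{lemma}

Let $h(z)=z\log z-z+1$, and define
\[
H(F|M)=\int_\OO Mh(F/M),\qquad D(F)=\frac14\int(FF_*-F'F'_*)\log\frac{FF_*}{F'F'_*}\dd b .
\]

\begin{definition}\label{def}
A function $F\ge0$ with an outgoing trace $\gamma_+F\ge0$ is an \emph{admissible renormalized solution} of \eqref{BE}--\eqref{BC} if the following hold for all $T,R>0$.
\begin{itemize}
\item $F(1+|v|^2+|\log F|)$ belongs to $L^\infty(0,T;L^1(\OO))$, and the same expression in $\gamma_+F$ is integrable on $(0,T)\times\Sigma_+$.
\item $Q^+(F,F)/(1+F)\in L^1(\Omega_T\times B_R)$. If $\beta\in C^1$ and $0\le\beta'(z)\le C/(1+z)$, then \eqref{G} holds for $g=\beta(F)$ and $\psi\in C_c^\infty([0,T]\times\bar\Omega\times\R^3)$, with $\Lambda g=\lambda\beta'(F)Q(F,F)$, $g(0)=\beta(F_0)$, $\gamma_-g=\beta(Z)$ and $\gamma_+g=\beta(\gamma_+F)$.
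\item Entropy inequality: for every $M=Ke^{-|v|^2}$ with $K>0$,
\begin{equation}\label{H}
\begin{split}
H(F(T)|M)&+\int_0^T\!\!\int_{\Sigma_+}Mh(\gamma_+F/M)\dd\mu\dd t+\lambda\int_{\Omega_T}D(F)\\
&\le H(F_0|M)+\int_0^T\!\!\int_{\Sigma_-}Mh(Z/M)\dd\mu\dd t .
\end{split}
\end{equation}
\item Virial inequality:
\begin{equation}\label{vir}
\int_{\OO_T}|v|^2F\le\Big[\int_\OO x\cdot v\,F\Big]_0^T+\int_0^T\!\!\int_{\Sigma_+}x\cdot v\,\gamma_+F\dd\mu\dd t-\int_0^T\!\!\int_{\Sigma_-}x\cdot v\,Z\dd\mu\dd t .
\end{equation}
\end{itemize}
\end{definition}

Apply Lemma \ref{green} to $F/(1+F)$ and use the chain rule along characteristics. This shows that we may also renormalize with Lipschitz, piecewise $C^1$ functions of $F$ that are constant for large $F$. They may depend on the parameter $v$, and they commute with the traces.

\begin{remark}\label{exist}
The DiPerna-Lions construction gives admissible solutions for all data \eqref{IC}, \eqref{Z}. Indeed, in \cite[Theorem 2.7 and Sections 3--4]{JZ} a solution with the first two properties is obtained from solutions $F^n$ of truncated equations, which have the same collision invariants and satisfy the $H$-theorem. The bounds in the first item are uniform in $n$, and $F^n(t)$, $\gamma_+F^n$ converge weakly in $L^1$ to $F(t)$, $\gamma_+F$. Then \eqref{H} follows from convexity and the lower semicontinuity of the dissipation \cite{DL2}. Multiplication by $x\cdot v$ gives equality in \eqref{vir} for $F^n$. The right side converges, by the energy bounds on $F^n$ and $\gamma_+F^n$, and the left side is lower semicontinuous. So \eqref{vir} only expresses the sign of the momentum defect, as in \cite{LM}.
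\end{remark}

From now on $C$ denotes constants depending only on $A$, $c_0$ and $\ell$, unless a subscript indicates otherwise.

\subsection{Existence of a bounded solution}

\begin{theorem}\label{thm-f}
Assume \eqref{Z}. There are $\lambda_1,\nu_0>0$ and $K\ge1$, depending only on $A,c_0,\ell$, with the following property. For $0<\lambda\le\lambda_1$, the problem \eqref{BE}, \eqref{BC} has a mild solution $f$ on $\R\times\OO$ such that, with $M=Ke^{-|v|^2}$,
\begin{equation}\label{f}
0\le f\le\tfrac12M,\qquad\nu[f]\ge\nu_0,\qquad Q^+(f,f)\le\tfrac{\nu_0}8M\ \text{ for }|v|\le1 .
\end{equation}
If $Z$ is independent of time, or periodic in time, then so is $f$, with the same period.
\end{theorem}

\subsection{Global stability}
We fix this $M$ and put $h_+(z)=h(\max\{z,1\})$,
\[
\EE(t)=\int_\OO Mh_+(F(t)/M),\qquad \LL(t)=\EE(t)+\int_\OO\jv\,|F(t)-f(t)| .
\]
The number $\LL(0)$ is finite for every datum \eqref{IC}.

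\begin{theorem}\label{thm-main}
Assume \eqref{Z}. There are $\lambda_0\in(0,\lambda_1]$ and $C$, depending only on $A,c_0,\ell$, such that the following holds for $0<\lambda\le\lambda_0$, every $F_0$ satisfying \eqref{IC}, and every admissible renormalized solution $F$.
\begin{itemize}
\item Uniform stability:
\begin{equation}\label{main1}
\sup_{t\ge0}\LL(t)+\int_0^\infty\!\!\int_\OO|v|^2|F-f|+\int_0^\infty\!\!\int_{\Sigma_+}\jv|\gamma_+F-\gamma_+f|\dd\mu\dd t\le C\LL(0).
\end{equation}
In particular $H(F(t)|M)$, and hence the mass, energy and entropy, are bounded on $[0,\infty)$.
\item Convergence: $\|F(t)-f(t)\|_{L^1(\OO)}\to0$ as $t\to\infty$, and
\begin{equation}\label{main2}
\frac1T\int_0^T\|F(t)-f(t)\|_{L^1(\OO)}\dd t\le\frac{C\LL(0)}{\log(2+\lambda T)}\qquad(T>0).
\end{equation}
\item Uniqueness in the large: if $Z$ is independent of time, $f$ is the only admissible solution that is steady or periodic. If $Z$ has period $T_0$, $f$ is the only admissible solution whose period is a multiple of $T_0$.
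\end{itemize}
\end{theorem}

\begin{remark}
Nothing is assumed about regularity of $F$, uniqueness for the initial value problem, or conservation of energy. We make no claim for moderate Knudsen numbers or for reflecting walls. The threshold $\lambda_0$ is not explicit, because Lemma \ref{stab} is proved by compactness.
\end{remark}

We now describe the proof. The functional $\EE$ only sees the part of $F$ above $M$, so it receives nothing from the boundary. Collisions can increase it, however, and the obvious bound for this increase is $C\lambda$ times the mass. That bound is useless for a cold cloud. The main step, Proposition \ref{key}, replaces the mass by the kinetic energy, up to a small fraction of the dissipation. By \eqref{vir}, the time integral of the energy is controlled by the outgoing trace; the multiplier $x\cdot v$ is used for the same purpose in the steady theory \cite{AN02}. The trace is in turn controlled by the entropy flux, as in \cite{JZ}. These estimates form a loop containing one factor $\lambda$ and no constant depending on $F_0$.

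\section{Construction of the bounded solution}

\begin{proof}[Proof of Theorem \ref{thm-f}]
Let $M_0=e^{-|v|^2}$. For $L\ge1$ and $0<\delta\le1/L$, consider the set $\mathcal X$ of functions on $\R\times\OO$ with
\[
0\le f\le(2A+L\one_{|v|\le\delta})M_0,\qquad \int f\dd v\ge c_0/2 .
\]
It contains $Z^\flat$ and is complete for the norm $\|g\|=\int\jv\|g(\cdot,\cdot,v)\|_{L^\infty}\dd v$.

By \eqref{Carl}, $\iint M_0(v_*)\one_{|v'|\le\delta}|v-v_*|\dd\omega\dd v_*\le C\delta^2$. Since $L\delta\le1$, every $f\in\mathcal X$ satisfies
\[
Q^+(f,f)\le C_1\jv M_0,\qquad\nu[f]\le C_1\jv,
\]
with $C_1$ depending only on $A$. The mass of $f$ in a ball of radius $s$ is at most $C(s^3+\delta^2)$. So there are $s_0$ and $R_0$, depending only on $A$ and $c_0$, such that for $\delta\le s_0$ and every $v$ the mass of $f$ in $B_{R_0}\setminus B(v,s_0)$ is at least $c_0/4$. Hence $\nu[f]\ge\nu_0\jv$, with $\nu_0=\nu_0(A,c_0)>0$. We now fix $L=1+C_1/\nu_0$ and $\delta=\min\{s_0,1/L\}$.

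Define $\mathcal Tf$ by integrating
\[
(\Lambda+\lambda\nu[f])\mathcal Tf=\lambda Q^+(f,f),\qquad\gamma_-\mathcal Tf=Z
\]
along characteristics. Since $\tau\le\ell/|v|$,
\[
Z^\flat-\lambda C_1\ell A\frac{\jv}{|v|}M_0\le\mathcal Tf\le AM_0+C_1\min\Big\{\frac1{\nu_0},\frac{\lambda\ell\jv}{|v|}\Big\}M_0 .
\]
Also $\mathcal Tf\ge0$, so $\mathcal T$ maps $\mathcal X$ into itself for small $\lambda$.

Let $f,g\in\mathcal X$ and $\phi(v)=\|(f-g)(\cdot,\cdot,v)\|_{L^\infty}$. The difference $k=\mathcal Tf-\mathcal Tg$ has zero incoming trace and solves
\[
(\Lambda+\lambda\nu[f])k=\lambda Q^+(f+g,f-g)-\lambda\nu[f-g]\,\mathcal Tg .
\]
Thus $|k|\le C\lambda|v|^{-1}(Q^+(M_0,\phi)+M_0\nu[\phi])$, and \eqref{gain} gives $\|k\|\le C\lambda\|f-g\|$. For small $\lambda$ there is therefore a unique fixed point $f\in\mathcal X$. By uniqueness, it is invariant under each time translation that preserves $Z$. Finally, \eqref{f} holds with $K=\max\{4A+2L,\,16C_1/\nu_0\}$.
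\end{proof}

\section{Estimates of the collision operator}\label{sec-coll}

In this section all functions depend on the velocity only.

\subsection{Distance to the Maxwellians}
Lower bounds for the dissipation in terms of a distance to the Maxwellians go back to \cite{Des89}. We need one that assumes no bound on moments or entropy. Its proof combines the compactness argument of \cite{Lio} with a spectral gap, following the scheme of \cite{BE}. Put
\[
\II(\varphi)=\int(\varphi\varphi_*-\varphi'\varphi'_*)^2\dd b .
\]

\begin{lemma}\label{stab}
There are absolute constants $\epsilon_0,C_0>0$ with the following property. Suppose that $\varphi\ge0$,
\begin{equation}\label{norm}
\int\varphi^2=1,\qquad\int_{B_1}\varphi^2=\sup_u\int_{B(u,1)}\varphi^2=\tfrac12 ,
\end{equation}
and $\II(\varphi)\le\epsilon_0$. Then $\|\varphi-\sqrt{\MM}\|_{L^2}^2\le C_0\II(\varphi)$ for some Maxwellian $\MM$ of temperature at most $C_0$.
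\end{lemma}

\begin{proof}
Otherwise there are $\varphi_n$ satisfying \eqref{norm}, with $\II_n=\II(\varphi_n)\le1/n$, for which the conclusion fails with $C_0=n$. We may assume $\varphi_n\rightharpoonup\varphi$ in $L^2$.

\emph{Step 1. Tightness.} Let $t_n(R)=\int_{|v|>R}\varphi_n^2$, with $R\ge2$. If $|v|>R$ and $|v_*|\le1$, then $|v-v_*|\ge R/2$ and $\max\{|v'|,|v'_*|\}>R/2$. On this set integrate the inequality
\[
\varphi_n^2\varphi_{n*}^2\le2(\varphi_n\varphi_{n*}-\varphi_n'\varphi_{n*}')^2+2(\varphi_n'\varphi_{n*}')^2 .
\]
In the last term exchange the primed and unprimed variables and use \eqref{cap}. This gives $t_n(R)\le4\II_n+CR^{-2}t_n(R/2)$, so $\limsup_n t_n(R)\le CR^{-4}$. Thus $(\varphi_n^2)$ is tight and $\varphi^2$ has finite energy.

\emph{Step 2. The limit is not zero.} Let $\psi_n=\varphi_n\one_{B_R}$ and $\Psi_n(t,x)=\int e^{i(x\cdot v+t|v|^2)}\psi_n\dd v$. Up to a constant, $\Psi_n^2$ is the Fourier transform of $|v-v_*|\int\psi_n'\psi_{n*}'\dd\omega$, viewed as a function of $(|v|^2+|v_*|^2,v+v_*)$; compare \cite{Fos}. We use Plancherel's theorem, the Strichartz inequality $\|\Psi_n\|_{L^{10/3}(\R^4)}\le C\|\psi_n\|_{L^2}$ \cite{Str}, and $\|\Psi_n\|_{L^\infty}\le\|\psi_n\|_{L^1}$. They give
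\[
\int\psi_n\psi_{n*}\psi_n'\psi_{n*}'\dd b=c\|\Psi_n\|_{L^4}^4\le C\|\psi_n\|_{L^1}^{2/3}.
\]
Suppose $\varphi=0$. Since $\varphi_n\ge0$, the right side tends to zero for each $R$. Let $\chi(z)=|z|^2e^{-|z|^2}\le|z|$. By tightness and the Cauchy-Schwarz inequality,
\[
\iiint\varphi_n\varphi_{n*}\varphi_n'\varphi_{n*}'\,\chi(v-v_*)\dd\omega\dd v_*\dd v\to0 .
\]
As $\II_n\to0$, it follows that $\iint\varphi_n^2\varphi_{n*}^2\chi(v-v_*)\to0$. But by \eqref{norm} the pairs with $|v-v_*|>1$ carry at least half of the mass of $\varphi_n^2\varphi_{n*}^2$. This contradicts tightness.

\emph{Step 3. Strong convergence.} Let $Q^+_\chi$ be the gain operator with kernel $\chi(v-v_*)$. By the Cauchy-Schwarz inequality it is bounded from $L^2\times L^2$ to $L^2$, and
\[
\|\varphi_n\,(\chi*\varphi_n)-Q_\chi^+(\varphi_n,\varphi_n)\|_{L^2}^2\le C\II_n .
\]
The smoothing theorem for the gain term \cite{Lio,BD} gives $\|Q^+_\chi(\psi,\psi)\|_{H^1}\le C_R\|\psi\|_{L^2}^2$ for $\psi$ supported in $B_R$. With Step 1, this makes $Q_\chi^+(\varphi_n,\varphi_n)$ precompact in $L^2$. Moreover $\chi*\varphi_n$ converges locally uniformly to $\chi*\varphi$, which is everywhere positive by Step 2. Hence $\varphi_n\to\varphi$ in $L^2_{\rm loc}$, and in $L^2$ by tightness. Now $\varphi^2$ has mass one and finite energy, and $\varphi\varphi_*=\varphi'\varphi'_*$ a.e. Such a density is a Maxwellian; see for instance \cite{BGP}.

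\emph{Step 4. Linearization.} Let $\MM_n$ minimize $\|\varphi_n-\sqrt\MM\|_{L^2}$ as the parameters of $\MM$ range over a small closed ball centered at those of $\varphi^2$. The minimizers converge to the center. So for large $n$ the function $k_n=\varphi_n-\sqrt{\MM_n}$ is orthogonal to $(1,v,|v|^2)\sqrt{\MM_n}$, and $k_n\to0$ in $L^2$.

Let $\mathrm{d}b_1=\min\{1,|v-v_*|\}\dd\omega\dd v_*\dd v$. The spectral gap theorem \cite{BM} states that
\[
\int\MM\MM_*(g+g_*-g'-g'_*)^2\dd b_1\ge c^2\int g^2\MM\dd v
\]
whenever $g\perp1,v,|v|^2$ in $L^2(\MM\dd v)$. By translation and scaling, $c>0$ is uniform for parameters in a compact set. Expand $\varphi_n=\sqrt{\MM_n}+k_n$ in $\II_n$ and take $g=k_n/\sqrt{\MM_n}$. For large $n$ we obtain
\[
\II_n^{1/2}\ge c\|k_n\|_{L^2}-2\|k_n\|_{L^2}^2\ge\tfrac c2\|k_n\|_{L^2},
\]
which contradicts the choice of $\varphi_n$.
\end{proof}

\subsection{The truncated entropy production}
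Let $F(v)\ge0$ have finite entropy, mass $\rho=\int F$ and energy $E=\int|v|^2F$. We put
\begin{gather*}
G=F/M,\qquad\tG=\max\{G,1\},\qquad\tF=M\tG,\qquad\mathrm{d}\Pi=MM_*\dd b,\\
X=GG_*,\qquad X'=G'G'_*,\qquad Y=\tG\tG_*,\qquad Y'=\tG'\tG'_* ,\\
p=(X-X')\log(Y/Y'),\qquad P^\pm=\frac14\int p_\pm\dd\Pi .
\end{gather*}
Here $p_\pm\ge0$ are the positive and negative parts of $p$. Formally, $-\int Q(F,F)\log\tG\dd v=P^+-P^-$. With $W=\tG+\tG_*+\tG'+\tG'_*$, we have
\begin{equation}\label{W}
0\le Y'-X'\le W,\qquad\int W\dd\Pi\le C(1+\rho+E).
\end{equation}
Indeed, either $Y'=X'$ or one factor of $Y'$ equals one.

The collisions not controlled by $P^+$ will be collected in a single remainder. Let
\[
\theta(v)=e^{\jv},\qquad m(v)=e^{-\frac9{10}|v|^2},\qquad q=\min\Big\{1,\frac{Y'}{\tG_*},\frac{\tG_*}{X'}\Big\},\qquad\RR=\int m\,\tF_*\sqrt q\dd b .
\]

\begin{lemma}\label{alg}
We have
\begin{gather}
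P^-\le\int\one_{G<1}\,X'\log_+\frac{G_*}{Y'}\dd\Pi\le C\RR,\label{a1}\\
\int_{G<\theta}\jv|Q(F,F)|\dd v\le4P^++C\RR,\label{a2}\\
\II(\sqrt F)\le8P^++C(1+\rho+E).\label{a3}
\end{gather}
\end{lemma}

\begin{proof}
Suppose $p<0$, say with $X<X'$ and $Y>Y'$. Then $Y>X$ and $Y>1$, so one of $G,G_*$ is below one and the other above. Thus $\{p<0\}$ consists of four symmetric copies of the set where $X<X'$, $G<1$ and $Y=G_*>Y'$. This gives the first inequality in \eqref{a1}. Where $Y'<G_*$ we have $q=Y'/G_*$, and the integrand is at most $G_*q\log(1/q)\le G_*\sqrt q$. This gives the second.

For \eqref{a2} let $G<\theta$, so that $\tG_*\le Y\le\theta\tG_*$. There are four cases.
\begin{itemize}
\item If $X'\ge\theta^2\tG_*$, then $X'>X$ and $Y'/Y\ge\theta$. So $\jv|X-X'|\le p$.
\item If $Y'\le\tG_*/\theta$ and $X\ge X'$, then $Y/Y'\ge\theta$. Again $\jv|X-X'|\le p$.
\item If $Y'\le\tG_*/\theta$ and $X<X'$, then $|X-X'|\le Y'=q\tG_*$.
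\item Otherwise $q\ge\theta^{-2}$ and $|X-X'|\le\theta^2\tG_*$.
\end{itemize}
In every case $\jv|X-X'|\le p_++\theta^4\tG_*\sqrt q$. Since $\theta^4M\le Cm$, \eqref{a2} follows.

For \eqref{a3} we may assume $X\ge X'$. If $X-X'\le2W$, then $(\sqrt X-\sqrt{X'})^2\le2W$. If not, \eqref{W} gives $Y'\le(X+X')/2$, whence
\[
p\ge(X-X')\log\frac{2X}{X+X'}\ge\frac{(X-X')^2}{2X}\ge\frac12(\sqrt X-\sqrt{X'})^2 .\qedhere
\]
\end{proof}

The next estimate is the core of the paper. The mass $\rho$ does not appear on its right side.

\begin{proposition}\label{key}
For every $\eta\in(0,1]$ there is $C_\eta$, depending only on $\eta$ and $K$, such that
\[
\RR\le\eta P^++C_\eta(1+E).
\]
\end{proposition}

\begin{proof}
Since $q\le1$, we have $\RR\le C(1+\rho+E)$. We may therefore assume
\begin{equation}\label{red}
\rho\ge N(1+E),\qquad P^+\le C\rho/\eta,
\end{equation}
where $N$ is large in terms of $\eta$ and $K$. The constants below do not depend on $N$.

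Let $r$ be the least radius of a ball carrying mass $\rho/2$, and let $B(u,r)$ be such a ball. Chebyshev's inequality gives $\rho r^2\le2E$ and $\rho(|u|-r)_+^2\le2E$. Hence
\begin{equation}\label{ru}
\rho r^2\le2E,\qquad\rho|u|^2\le8E .
\end{equation}
In particular $r$ and $|u|$ are small when $N$ is large.

\emph{Step 1. Reduction.} The region $|v_*|>1$ contributes at most $C(1+E)$ to $\RR$. For $|v_*|\le1$, conservation of energy gives $m\le Cm'm'_*$. Let
\[
V=\{v:G(v)>e^{|v|^2/10}\},
\]
so that $m\le F$ on $V$. If $v'\notin V$, then $q\le Y'/\tG_*$ yields
\[
m'm'_*\tF_*\sqrt q\le(\tF_*\tF'_*)^{1/2}e^{-|v'|^2/2}.
\]
Use \eqref{Carl}, integrating first over the plane in which $v'$ lies. The contribution of this region is at most
\[
C\iint\frac{\tF(y)^{1/2}\tF(z)^{1/2}}{|y-z|}\dd y\dd z\le C\int|y|^2\tF(y)\dd y\le C(1+E).
\]
The first inequality is the dual form of Hardy's inequality. It follows from Schur's test and the identity $\int|z|^{-5/2}|y-z|^{-1}\dd z=16\pi|y|^{-1/2}$. The region $v'_*\notin V$ is symmetric. It remains to estimate
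\[
\RR_1=\int\one_{|v_*|\le1}\one_{v',v'_*\in V}\,m'm'_*\,\tF_*\min\{s,1/s\}^{1/2}\dd b,\qquad s=\frac{G'G'_*}{\tG_*} .
\]

\emph{Step 2. The case $r\le\rho^{-1/40}$.} Here the core is so cold that the faster particles are controlled by $P^+$. By symmetry we may restrict \eqref{Carl} to $|z|\le|y|$, a disc of area $\pi|y|^2$. So
\[
\RR_1\le C\int_{|v_*|\le1}\tF_*\int_V|v'-v_*|\,m(v')\dd v'\dd v_* .
\]
The part of the inner integral where $|v'-u|\le\max\{\sqrt r,|v_*-u|\}$ is at most $C(r^2+|v_*-u|^2)$, because $|v_*-u|\le2$. On the other part, $|v'-v_*|\le2|v'-u|$. By \eqref{ru},
\begin{equation}\label{R1}
\RR_1\le C(1+E)+CI(\sqrt r),\qquad I(R)=\rho\int_{G>1,\ |v-u|>R}|v-u|F\dd v .
\end{equation}

Let $9r\le R\le1$, and let $\Gamma$ be the set of collisions with
\[
G>1,\quad G_*>1,\quad|v-u|>R,\quad|v_*-u|\le r,\quad\min\{|v'-v_*|,|v'_*-v_*|\}\ge\tfrac12|v-v_*| .
\]
The ratio $|v'-v_*|^2/|v-v_*|^2$ is uniformly distributed on $[0,1]$, so the last condition holds for half of the vectors $\omega$. The admissible $v_*$ carry mass at least $\rho/2-\int M\ge\rho/4$. Also $|v-v_*|\ge\frac89|v-u|$. Hence $I(R)\le9\int_\Gamma X\dd\Pi$.

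On $\Gamma$ we have $X=Y$. Distinguishing whether $X\ge\kappa Y'$ or not, as in \cite{Ark}, we get
\[
X\le\frac{2p_+}{\log\kappa}+\kappa Y'\qquad(\kappa\ge2).
\]
Moreover $|v'-u|$ and $|v'_*-u|$ exceed $R/3$ on $\Gamma$. Exchange the primed and unprimed variables and apply \eqref{cap} to $B(u,r)$. This gives
\[
\int_\Gamma Y'\dd\Pi\le\frac{Cr^2}R\Big(\int_{|v-u|>R/3}\tF\dd v\Big)^2\le\frac{Cr^2}{R^2}\big(1+I(R/3)\big).
\]
In the last step we used that the mass of $F$ on $\{G>1,\,|v-u|>R/3\}$ is bounded both by $\rho$ and by $3I(R/3)/(\rho R)$. Take $\kappa=r^{-1/4}$. For $N$ large and $r^{3/4}\le R\le1$, we obtain
\[
I(R)\le\frac{CP^+}{\log(1/r)}+r^{1/5}\big(1+I(R/3)\big).
\]
For $N$ large we have $3^{-400}\sqrt r\ge r^{3/4}$, so this can be iterated $400$ times starting from $R=\sqrt r$. Since $I\le C\rho^2$ and $r^{80}\le\rho^{-2}$, the result is
\[
I(\sqrt r)\le\frac{CP^+}{\log(1/r)}+C .
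\]
As $\log(1/r)\ge\frac1{40}\log N$, the proposition follows in this case from \eqref{R1}.

\emph{Step 3. The case $r>\rho^{-1/40}$.} Now \eqref{ru} gives
\begin{equation}\label{slack}
\rho^{19/20}\le2E .
\end{equation}
The function $\varphi(y)=(r^3F(u+ry)/\rho)^{1/2}$ satisfies \eqref{norm}. By \eqref{a3} and \eqref{red},
\[
\II(\varphi)=\frac{\II(\sqrt F)}{\rho^2r}\le C_\eta\rho^{-39/40}\le\epsilon_0
\]
for $N$ large. Lemma \ref{stab}, scaled back, provides a Maxwellian $\MM$ of temperature $\Theta$ with
\[
\|\sqrt F-\sqrt\MM\|_{L^2}^2\le C_\eta\rho^{1/40},\qquad\Theta\le C_0r^2\le\tfrac14 .
\]
Let $\mathcal N=\{G\ge\rho^{1/8},\ \MM/F\notin[\frac14,4]\}$. On this set $(\sqrt F-\sqrt\MM)^2\ge F/4\ge\rho^{1/8}M/4$. So $\int_{\mathcal N}M\le C_\eta\rho^{-1/10}$.

We discard three regions from $\RR_1$. The region $\tG_*\le\rho^{1/2}$ contributes at most $C\rho^{1/2}$. The region $s\le\rho^{-1/4}$ contributes at most $C\rho^{7/8}$. By \eqref{Carl} and the Cauchy-Schwarz inequality, the region where $v'$ or $v'_*$ lies in $\mathcal N$ contributes at most
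\[
C\rho\sup_{v_*}\int_{\mathcal N}\frac{m(v')}{|v'-v_*|}\dd v'\le C\rho\Big(\int_{\mathcal N}M\Big)^{1/2}\le C_\eta\rho^{19/20}.
\]
All three are bounded by $C_\eta E$, by \eqref{slack}.

In the remaining region $G'G'_*\ge\rho^{1/4}$. By symmetry assume $G'\ge\rho^{1/8}$. Since $v'\notin\mathcal N$, the number $s$ lies within a factor $4$ of
\[
\bar s=\frac{G'_*}{\tG_*}\,\frac{\MM(v')}{M(v')} .
\]
Fix $v_*$ and $v'_*$ in \eqref{Carl}. On the plane described by $v'$, we have $\bar s=ce^{-a|z-z_0|^2}$, where $c>0$ and $a=\frac1{2\Theta}-1\ge\frac1{4\Theta}$. Whatever the values of $c$ and $z_0$,
\[
\int_{\R^2}\min\{\bar s,1/\bar s\}^{1/2}\dd z\le\frac\pi a\int_0^\infty\min\{\sigma,1/\sigma\}^{1/2}\frac{\mathrm{d}\sigma}\sigma\le16\pi\Theta .
\]
We then integrate against $\tF_*\,m(v'_*)/|v'_*-v_*|$. The result is at most $C\rho\Theta\le C\rho r^2\le CE$, which completes the proof.
\end{proof}

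\subsection{Comparison with the bounded solution}
Let $f(v)$ satisfy \eqref{f}, and put
\begin{gather*}
J=\int|v|^2|F-f|\dd v,\qquad w=|\min\{F,\theta M\}-f|,\\
S=\operatorname{sgn}(F-f)\big(\one_{G<\theta}\,Q(F,F)-Q(f,f)\big)+\nu_0w .
\end{gather*}
For $0<\delta\le1$ let $\zeta_\delta(v)=\jv+\delta^{-1}\one_{|v|\le\delta}$. We now remove the additive constant from Proposition \ref{key}.

\begin{proposition}\label{comp}
There is a constant $C_*$, independent of $\delta$, such that
\begin{gather}
P^-\le\tfrac12P^++CJ,\label{c1}\\
\int\zeta_\delta S_+\dd v\le C_\delta(P^++J)+C_*\int w\dd v.\label{c2}
\end{gather}
\end{proposition}

\begin{proof}
Put $\Xi=\int_{|v|\le1}F\log_+G\dd v$. We first claim that, for some $J_0\in(0,1]$ depending only on $K$ and $\nu_0$,
\begin{equation}\label{small}
J\le J_0\quad\Longrightarrow\quad P^+\ge\tfrac{\nu_0}2\,\Xi,\qquad P^-\le\tfrac{\nu_0}4\,\Xi+CJ .
\end{equation}

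Let $U=\{G>1\}$, $f_1=F\one_{U^c}$ and $\phi=|f_1-f|+M\one_U$. On $U$ we have $F-f\ge M/2\ge f$. So $\phi\le2M$ and $\phi\le3|F-f|$ everywhere, and $\int\phi\le Cs^3+3J/s^2$ for all $s>0$. By the Cauchy-Schwarz inequality,
\[
\epsilon:=\sup_{|v_*|\le1}\int\phi\,\big(|v-v_*|+|v-v_*|^{-1}\big)\dd v
\]
tends to zero with $J$, uniformly in $F$ and $f$. For $|v_*|\le1$, \eqref{Carl} gives $Q^+(\phi,M)(v_*)\le C\epsilon M_*$. With \eqref{f} and $MM_*=M'M'_*$, we deduce for such $v_*$ that
\begin{gather}
\nu[f_1](v_*)\ge\nu_0-\epsilon,\qquad Q^+(f_1,f_1)(v_*)\le(\tfrac{\nu_0}8+C\epsilon)M_*,\label{e1}\\
\iint M(\one_{v'\in U}+\one_{v'_*\in U})|v-v_*|\dd\omega\dd v\le C\epsilon .\label{e2}
\end{gather}

Let $\Gamma_1$ be the set where $v_*\in U\cap B_1$ and $v,v',v'_*\notin U$. On it $p=(X-X')\log G_*$ and $M_*\le F_*$. Its four copies under the symmetries of $\mathrm{d}\Pi$ are disjoint. So \eqref{e1} and \eqref{e2} give
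\[
P^+\ge\int_{\Gamma_1}(FF_*-F'F'_*)\log G_*\dd b\ge(\tfrac78\nu_0-C\epsilon)\,\Xi .
\]
The integrand in \eqref{a1} is at most $(G_*-1)_+\le G_*\log_+G_*$. Hence the region $|v_*|>1$ contributes at most $CJ$ to $P^-$. By \eqref{e2}, the region where $|v_*|\le1$ and one of $v',v'_*$ lies in $U$ contributes at most $C\epsilon\Xi$. What remains lies in $\Gamma_1$, and by \eqref{e1} it contributes at most $(\frac{\nu_0}8+C\epsilon)\Xi$. This proves \eqref{small}.

Inequality \eqref{c1} follows from \eqref{small} if $J\le J_0$. If $J>J_0$, then $1+E\le CJ$, and \eqref{c1} follows from \eqref{a1} and Proposition \ref{key}.

To prove \eqref{c2}, let $\rho_1=\int_{G\ge\theta}F\dd v$. On this set $\log G\ge1$ and $F\le2|F-f|$, so $\rho_1\le\Xi+2J$. By \eqref{small},
\begin{equation}\label{rho1}
\rho_1\le C(P^++J)\qquad\text{if }J\le J_0 .
\end{equation}
Suppose that $J>J_0$ or $\rho_1>1$. Then $1+E\le C(P^++J)$. We also have $S_+\le\one_{G<\theta}|Q(F,F)|+C\theta M$. So \eqref{c2} follows from \eqref{a2} and Proposition \ref{key}.

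Suppose finally that $J\le J_0$ and $\rho_1\le1$, so that $|F|_2\le C$. On $\{G\ge\theta\}$ we have $S_+\le C\theta M\le CF$, and \eqref{rho1} applies. On $\{G<\theta\}$ we have $w=|g|$, where $g=F-f$, and
\[
Q(F,F)-Q(f,f)=Q^+(F+f,g)-F\nu[g]-g\nu[f].
\]
Since $\nu[f]\ge\nu_0$, it follows there that $S_+\le Q^+(F+f,|g|)+\theta M\nu[|g|]$. Now $\zeta_\delta\le\jv+|v|^{-1}$ for every $\delta$. So \eqref{gain} gives
\[
\int_{G<\theta}\zeta_\delta S_+\dd v\le C|g|_2\le C\Big(\int w\dd v+\rho_1+J\Big),
\]
with $C$ independent of $\delta$. We conclude by \eqref{rho1}.
\end{proof}

\section{Proof of Theorem \ref{thm-main}}

Let $F$ be an admissible renormalized solution. We apply Section \ref{sec-coll} to $F(t,x,\cdot)$ and $f(t,x,\cdot)$, so that $P^\pm$ and $J$ become functions of $(t,x)$. The quantity
\[
\mathcal J(T)=\int_{\Omega_T}J=\int_{\OO_T}|v|^2|F-f|
\]
is finite for each $T$. We bound first $\EE$ and then $w$ in terms of $\lambda\mathcal J$.

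\begin{lemma}[Truncated entropy inequality]\label{L1}
For all $T>0$,
\[
\EE(T)+\int_0^T\!\!\int_{\Sigma_+}Mh_+(\gamma_+F/M)\dd\mu\dd t+\frac\lambda2\int_{\Omega_T}P^+\le\EE(0)+C\lambda\mathcal J(T).
\]
\end{lemma}

\begin{proof}
The function $h_+$ is not an allowed renormalization, so we subtract $h-h_+$ from \eqref{H}. Let
\[
\beta_n(z)=\int_z^\infty\min\{n,\log_+(1/y)\}\dd y .
\]
These functions are Lipschitz, vanish for $z\ge1$, and increase to $h-h_+\le1$.

Put $p_0=(X-X')\log(X/X')$, which is integrable for $\mathrm{d}\Pi\dd x\dd t$ on $(0,T)$ by \eqref{H}. Since $X'\le2X+3p_0$, both the gain and the loss term are integrable on $\{G\le1\}\subset\OO_T$. Thus \eqref{G} holds for $g=M\beta_n(G)$ and $\psi=1$, and its collision term may be symmetrized. Subtracting this identity from \eqref{H}, we obtain \eqref{H} with $h$ replaced by $h-\beta_n$ and $D(F)$ replaced by $\frac14\int p_n\dd\Pi$, where
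\[
p_n=p_0-(X-X')\big(\beta_n'(G)+\beta_n'(G_*)-\beta_n'(G')-\beta_n'(G'_*)\big).
\]

Since $p_0$ is finite a.e., $X$ and $X'$ vanish together outside a null set. So $p_n\to p$ a.e. If $X>X'>0$, the bracket is at most $\log(Y'/X')$, and by \eqref{W}
\[
p_n\ge(X-X')\log(X/Y')\ge-(Y'-X)_+\ge-W .
\]
The case $X<X'$ is symmetric, and $W$ is integrable. Fatou's lemma therefore gives \eqref{H} with $h_+$ in place of $h$ and $P^+-P^-$ in place of $D(F)$. The incoming term vanishes because $Z\le M$. It remains to use \eqref{c1}.
\end{proof}

\begin{lemma}\label{L2}
For all $T>0$,
\[
\int_\OO\jv w(T)+\int_0^T\!\!\int_{\Sigma_+}\jv\gamma_+w\dd\mu\dd t+\int_{\OO_T}(|v|^2+\lambda)w\le C\LL(0)+C\lambda\mathcal J(T).
\]
\end{lemma}

\begin{proof}
By the chain rule along characteristics,
\begin{equation}\label{weq}
\Lambda w+\lambda\nu_0w=\lambda S,\qquad\gamma_-w=0 .
\end{equation}
Fix $\delta=\min\{1,\nu_0/(3C_*)\}$ and set
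\[
\psi=\zeta_\delta(v)\Big(2-\frac{x\cdot v}{\ell|v|}\Big).
\]
Then $\zeta_\delta\le\psi\le3\zeta_\delta$ and $-\Lambda\psi=\zeta_\delta|v|/\ell$. Use $\psi\one_{|v|\le R}$ in \eqref{G}, let $R\to\infty$, and apply \eqref{c2}:
\begin{align*}
\int_\OO\zeta_\delta w(T)&+\int_0^T\!\!\int_{\Sigma_+}\zeta_\delta\,\gamma_+w\dd\mu\dd t+\int_{\OO_T}\zeta_\delta\Big(\frac{|v|}\ell+\lambda\nu_0\Big)w\\
&\le C\LL(0)+C\lambda\int_{\Omega_T}(P^++J)+3C_*\lambda\int_{\OO_T}w .
\end{align*}
For $|v|\le\delta$ we have $\nu_0\zeta_\delta\ge\nu_0+3C_*$, so this part of the last term is absorbed on the left. For $|v|>\delta$ we have $w\le\delta^{-2}|v|^2|F-f|$, so that part is at most $C\lambda\mathcal J(T)$. Lemma \ref{L1} bounds the term containing $P^+$.
\end{proof}

\medskip\noindent{\bf Uniform stability.}
For $z\ge e$ we have $z\log z\le3h(z)$. Since $|F-f|=w+(F-\theta M)_+$, it follows that
\begin{equation}\label{split}
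\jv|F-f|\le\jv w+3Mh_+(G),
\end{equation}
and likewise for the traces. Lemmas \ref{L1} and \ref{L2} then give
\begin{equation}\label{almost}
\LL(T)+\int_0^T\!\!\int_{\Sigma_+}\jv|\gamma_+F-\gamma_+f|\dd\mu\dd t+\int_{\OO_T}|v|^2w\le C\LL(0)+C\lambda\mathcal J(T).
\end{equation}
Because of its Gaussian bound, $f$ satisfies \eqref{vir} with equality. When we subtract this identity from \eqref{vir}, the incoming terms cancel. Using also $|F-f|\le F-f+2w$, we find
\[
\mathcal J(T)\le\ell\Big(\LL(T)+\LL(0)+\int_0^T\!\!\int_{\Sigma_+}\jv|\gamma_+F-\gamma_+f|\dd\mu\dd t\Big)+2\int_{\OO_T}|v|^2w .
\]
By \eqref{almost}, $\mathcal J(T)\le C_2\LL(0)+C_2\lambda\mathcal J(T)$, where $C_2$ depends only on $A,c_0,\ell$. We choose
\[
\lambda_0=\min\{\lambda_1,1/(2C_2)\}.
\]
Then $\mathcal J(T)\le2C_2\LL(0)$ for all $T$, and \eqref{almost} yields \eqref{main1}. The bound on $H(F|M)$ follows from $h\le h_++1$.

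\medskip\noindent{\bf Convergence.}
Lemmas \ref{L1} and \ref{L2} and \eqref{c2} now imply
\begin{equation}\label{wint}
\lambda\int_0^\infty\!\!\int_\OO(w+S_+)\le C\LL(0).
\end{equation}
By \eqref{weq}, $\|w(t)\|_{L^1}\le\|w(s)\|_{L^1}+\lambda\int_s^\infty\!\int_\OO S_+$ for $t\ge s$. With \eqref{wint}, this shows that $\|w(t)\|_{L^1}\to0$.

Let $\kappa>1$. Where $\theta\le G\le\kappa\theta$, we have $F\le\kappa\theta M\le2\kappa w$. Where $G>\kappa\theta$, we have $F\le3Mh_+(G)/\log\kappa$. Therefore
\[
\|F(t)-f(t)\|_{L^1}\le(1+2\kappa)\|w(t)\|_{L^1}+\frac{C\LL(0)}{\log\kappa}.
\]
Letting $t\to\infty$ and then $\kappa\to\infty$ proves the convergence. If $\lambda T\ge1$, we take $\kappa=\sqrt{2+\lambda T}$, average over $(0,T)$ and use \eqref{wint} to obtain \eqref{main2}. If $\lambda T<1$, \eqref{main2} is contained in \eqref{main1}.

\medskip\noindent{\bf Uniqueness in the large.}
In each of the stated cases $F-f$ is periodic in time. By \eqref{main1}, $|v|^2|F-f|$ is integrable on $(0,\infty)\times\OO$. Hence $F=f$ almost everywhere, and Theorem \ref{thm-main} is proved. \qed

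\end{document}
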